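\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Pen}{\mathrm{Pen}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title{Learning Ising Models in Total Variation:\\ A Sharp Computational Threshold at Logarithmic Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine, under a standard cryptographic assumption, how strong the interactions of an Ising model can be before its distribution ceases to be learnable in polynomial time. Polynomially many samples always suffice to estimate an $n$-variable model in total variation, but the known general algorithms take time exponential in the \textit{width} $\lambda$, the largest total weight at a variable. We prove that polynomial-time learning is possible if and only if $\lambda=O(\log n)$, assuming that the decisional Diffie--Hellman problem is hard in asymmetric bilinear groups (SXDH). The lower bound holds for fully observed models on the square grid and for error as large as $1-n^{-c}$. It applies to every estimate whose density can be evaluated up to normalization, whether or not that estimate is an Ising model. Under the subexponential form of the assumption, the optimal running time is $e^{\Theta(\lambda)}$ for all widths between a constant multiple of $\log n$ and a small power of $n$. The proof embeds sets of computationally hidden size in a planar model whose faulty configurations are too rare to appear in the data.
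\end{abstract}

\section{Introduction}

The Ising model is the basic model for dependent binary data in statistical physics, spatial statistics and machine learning \citep{besag1974}. A natural goal is to estimate its distribution from independent samples, with error measured in total variation. The statistical side of this problem is understood. \citet{devroye2020} showed that $O(n^2/\epsilon^2)$ samples suffice for any model on $n$ variables, and that $O(n/\epsilon^2)$ suffice on a known graph of bounded degree. These bounds do not depend on the size of the parameters, but the estimators that achieve them are not efficient.

Efficient methods are known under additional conditions. One line of work recovers the parameters from local conditional distributions \citep{bresler2015,vuffray2016,klivans2017}. The best such algorithms cost $e^{O(\lambda)}\mathrm{poly}(n)$ for models of width $\lambda$. Other work exploits special structure, such as trees \citep{daskalakis2021,bhattacharyya2021}, random couplings \citep{gaitonde2024}, or functional inequalities \citep{daskalakis2025}. For recovering the graph, exponential dependence on the width is information-theoretically necessary \citep{santhanam2012}. That argument says nothing about total variation, where there is no statistical obstacle.

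This leaves open whether general Ising models can be learned in total variation in polynomial time, and if not, at what width the problem becomes hard; see \citet{daskalakis2025} for a recent account of the positive results. A convincing negative answer must allow the learner to leave the model class, since in practice one would happily accept a neural energy function or an autoregressive model. We give such an answer, conditional on a standard assumption.

\subsection{Contributions}

\begin{itemize}
\item We show that, under SXDH, Ising models of width $\lambda(n)$ are learnable in polynomial time exactly when $\lambda(n)=O(\log n)$. The lower bound has no hidden variables, uses a known planar graph, and allows any representation from which probability ratios can be approximated.

\item We prove a running time lower bound of $e^{\lambda/200}$ under subexponential SXDH. This matches the known algorithms up to the constant in the exponent.

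\item We give an unconditional embedding of balanced mixtures of efficiently recognizable sets into Ising models on the grid. Its error is $n^3e^{-\Omega(\lambda)}$ however sparse the sets are, which is what brings the lower bound down to logarithmic width.
\end{itemize}

\paragraph{Paper outline} Section~\ref{sec:setup} defines the problem and reviews the relevant earlier arguments. Section~\ref{sec:embed} presents the embedding, and Section~\ref{sec:hidden} constructs sets of hidden size. Section~\ref{sec:main} combines them into the lower bounds, and Section~\ref{sec:conc} concludes. Proofs are in the Appendix.

\section{Problem Setup}
\label{sec:setup}

An \textit{Ising model} on a graph with vertex set $\{1,\dots,n\}$ is a distribution on $\{0,1\}^n$ of the form
\begin{equation}
P(x)\propto e^{-H(x)},\qquad H(x)=\sum_{i<j}J_{ij}x_ix_j+\sum_i b_ix_i,
\end{equation}
where $J$ is symmetric and vanishes off the edges. We call the coordinates of $x$ \textit{spins}. The \textit{width} of the model is $\max_i\big(|b_i|+\sum_j|J_{ij}|\big)$. Recoding the spins as $\pm1$ changes the width by at most a constant factor. A \textit{grid model} is an Ising model on the $\sqrt n\times\sqrt n$ square grid, and in that context $n$ is always a perfect square.

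A \textit{learner with time $T$} is a randomized algorithm that receives independent samples from $P$, runs for at most $T$ steps, and outputs a description of a distribution $Q$ on $\{0,1\}^n$. We make one requirement of the description. Given $x,x'$ with $Q(x),Q(x')>0$, a fixed evaluation algorithm must compute
\begin{equation}
\label{eq:ratio}
\ln Q(x')-\ln Q(x)
\end{equation}
to within additive error $1$ in at most $T$ steps. The learner \textit{learns} a class \textit{to error $\epsilon$} if, for every $P$ in the class, $\TV(P,Q)\le\epsilon$ with probability at least $1/2$.

\begin{remark}
The normalizing constant cancels in \eqref{eq:ratio}. The learner may therefore output any efficiently computable energy function, and need not be able to sample from it or compute its partition function. In particular, the true model is an admissible output once its parameters are rounded. The hardness we prove lies in finding a good estimate, since a short one always exists.
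\end{remark}

\subsection{Existing upper and lower bounds}

The parameters of an Ising model are determined by local contrasts \citep{besag1974}. For instance, let $\pi_{ab}$ be the probability that $x_i=a$, $x_j=b$, and all other neighbors of $i$ and $j$ equal zero. Then
\begin{equation}
\label{eq:face}
J_{ij}=\ln\pi_{10}+\ln\pi_{01}-\ln\pi_{00}-\ln\pi_{11}.
\end{equation}
On a graph of bounded degree each of these four cells has probability $e^{-O(\lambda+1)}$, so all of them can be estimated from $e^{O(\lambda)}\mathrm{poly}(n)$ samples. The algorithm of \citet{klivans2017} achieves the same cost on arbitrary unknown graphs. It gives the following upper bound, which is not new.

\begin{proposition}
\label{prop:upper}
Ising models of width at most $\lambda$, on arbitrary graphs, can be learned to error $\epsilon$ in time $e^{O(\lambda)}\mathrm{poly}(n,1/\epsilon)$.
\end{proposition}

The closest lower bounds concern other tasks. \citet{bresler2014} and \citet{montanari2015} show that it is hard to recover parameters from sufficient statistics, without access to the samples. \citet{kearns1994} obtain cryptographic hardness for evaluating noisy parity distributions, which have interactions of high order. \citet{bogdanov2008} encode circuits in Markov random fields and prove hardness in the presence of hidden variables. \citet{bezakova2020} show that identity testing becomes hard at superlogarithmic width. There the algorithm must decide about a model that it is handed, whereas a learner may choose any model that fits.

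Our approach starts from \eqref{eq:face}. A learner with time $T$ almost never observes a cell whose probability is far below $1/T$. We build models in which the relative probabilities of the observed configurations are determined by the sizes of certain sets. Those sizes could be read off from the unobserved cells, but computing them from the observed data would break a cryptographic assumption.

\section{Embedding Sparse Sets at Small Width}
\label{sec:embed}

Let $C$ be a Boolean circuit with $m\ge 2$ inputs and $t$ NAND gates, and let $S\subseteq\{0,1\}^m$ be the set that it accepts. Suppose that $S$ is the union of nonempty sets $S_1,\dots,S_K$, where the first $K$ bits of every string in $S_i$ form the $i$th unit vector $u_i$. The \textit{balanced distribution} of $C$ picks $i$ uniformly, and then picks $w\in S_i$ uniformly.

\begin{proposition}
\label{prop:embed}
\textbf{(Embedding Result)} There is an absolute constant $a_0$ with the following property. For every perfect square $n\ge(m+t)^{a_0}$ there is a randomized map $\Enc:S\to\{0,1\}^n$, computable in polynomial time from $C$ and $n$ alone. For every $\beta\ge3\ln n$ there is a grid model $P$ of width at most $32\beta$ such that:
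\begin{enumerate}
\item[(i)] if $w$ has the balanced distribution, then the law of $\Enc(w)$ is within total variation $n^3e^{-\beta}$ of $P$;
\item[(ii)] there is $z>0$ such that $P(x)=z/|S_i|$ for every $i$, every $w\in S_i$ and every possible value $x$ of $\Enc(w)$.
\end{enumerate}
\end{proposition}

The parameters of $P$ depend on the sizes $|S_i|$, but the map $\Enc$ does not. Samples from $P$ can thus be simulated without knowing the sizes, although by (ii) the probability ratios of $P$ reveal how the sizes compare.

Representing logical constraints by ground states of planar spin systems is classical \citep{barahona1982}. A direct representation of $C$ would need weights of order $m$, because one faulty output gate could admit exponentially many rejected inputs. We instead pass the input through $m$ copies of $C$. If there are few faults, some copy is intact, and the configuration is determined by an accepted input together with a short record of the faults. If there are many, their cost outweighs the number of possible inputs. In both cases a fault contributes only $O(\log n)$ bits of entropy.

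\section{Sets of Hidden Size}
\label{sec:hidden}

\subsection{The assumption}

A \textit{bilinear group generator} takes a security parameter $\kappa$ and outputs a prime $p\ge2^\kappa$, cyclic groups $\G_1,\G_2,\G_3$ of order $p$, generators $g_1,g_2$ of the first two, and a nondegenerate bilinear map $e:\G_1\times\G_2\to\G_3$. Elements have unique encodings of a fixed length $\mathrm{poly}(\kappa)$. Membership in the groups, their operations and the map $e$ are computable in deterministic polynomial time.

The decisional Diffie--Hellman (DDH) problem in $\G_j$ is to distinguish $(g_j^\alpha,g_j^\gamma,g_j^{\alpha\gamma})$ from $(g_j^\alpha,g_j^\gamma,g_j^{\xi})$, for uniform $\alpha,\gamma,\xi\in\F_p$, given the output of the generator. The \textit{advantage} of a circuit is the absolute difference between its two acceptance probabilities.

The \textit{symmetric external Diffie--Hellman} (SXDH) assumption states that, for some generator, every polynomial-size family of randomized circuits has advantage $\kappa^{-\omega(1)}$ in both $\G_1$ and $\G_2$. It is a standard assumption in pairing-based cryptography \citep{groth2008}. \textit{Subexponential} SXDH states that, for some $\eta>0$ and all large $\kappa$, circuits of size $2^{\kappa^\eta}$ have advantage at most $2^{-\kappa^\eta}$.

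\subsection{Orthogonal subspaces in the exponent}

For $v\in\F_p^D$ write $[v]_j=(g_j^{v_1},\dots,g_j^{v_D})$. Given $[v]_1$ and $[y]_2$, one can test whether $v\cdot y=0$ by checking that $\prod_h e(g_1^{v_h},g_2^{y_h})=1$. Hence encodings in $\G_2$ of a spanning set of $V^\perp$ give a public membership test for $\{[v]_1:v\in V\}$, a set of size $p^{\dim V}$.

For integers $d,d'\ge1$ with $d+d'\le D$, define the source $\mathcal S_q(d,d')$ as follows. Choose uniformly a pair of mutually orthogonal subspaces $V,W\subseteq\F_p^D$ of dimensions $d$ and $d'$. Output $q$ independent uniform vectors of $V$ encoded in $\G_1$, and $q$ independent uniform vectors of $W$ encoded in $\G_2$.

\begin{lemma}
\label{lem:hidden}
Let $d,d'\ge1$ and $d+d'<D$. Suppose that a circuit distinguishes $\mathcal S_q(d,d')$ from $\mathcal S_q(d+1,d')$, or from $\mathcal S_q(d,d'+1)$, with advantage $\rho$. Then a circuit with $\mathrm{poly}(q,D,\kappa)$ additional gates has DDH advantage at least $\rho-2^{2-\kappa}$ in $\G_1$, respectively $\G_2$.
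\end{lemma}

So the size of the set stays hidden from someone who has both its membership test and many random members. Lemma~\ref{lem:hidden} is a version of the subspace-hiding arguments for dual pairing vector spaces \citep{okamoto2009,chen2012}, and uses the random self-reduction of DDH \citep{naor2004}. We include its proof for completeness.

\section{The Computational Threshold}
\label{sec:main}

We apply Proposition~\ref{prop:embed} to a mixture of such sets with independent random dimensions. An accurate estimate, evaluated at two fresh samples, reveals the difference between two of the dimensions. This yields the following reduction, which is unconditional.

\begin{theorem}
\label{thm:reduction}
For every bilinear group generator there is a constant $a\ge1$ such that the following holds for all large $\kappa$. Let $T\ge n\ge\kappa^a$. Suppose that a learner with time $T$ learns $n$-variable grid models of width at most $200\ln T$ to error $1-8/\sqrt\kappa$. Then a circuit of size $T^{O(1)}$ has DDH advantage at least $\kappa^{-3}$ in $\G_1$ or in $\G_2$.
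\end{theorem}

The width in Theorem~\ref{thm:reduction} depends on the time of the learner and not on the security parameter. We may therefore take $\kappa$ polynomial in $n$ while keeping the width logarithmic. This gives our main result.

\begin{theorem}
\label{thm:main}
\textbf{(Hardness Result)}
\begin{enumerate}
\item[(i)] Assume SXDH. There is $c>0$ such that, for every $A\ge1$ and all large $n$, no learner with time $n^A$ learns grid models of width at most $200A\ln n$ to error $1-n^{-c}$.
\item[(ii)] Assume subexponential SXDH. There is $c>0$ such that, for all large $n$ and all $\lambda$ with $200\ln n\le\lambda\le n^c$, learning grid models of width at most $\lambda$ to error $1-n^{-c}$ requires time greater than $e^{\lambda/200}$.
\end{enumerate}
\end{theorem}

Together with Proposition~\ref{prop:upper}, part (ii) shows that the optimal time for constant error is $e^{\Theta(\lambda)}$ throughout its range. Part (i) locates the boundary of polynomial time.

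\begin{corollary}
\label{cor:threshold}
Assume SXDH and fix $\epsilon\in(0,1)$. Grid models of width at most $\lambda(n)$ can be learned to error $\epsilon$ in polynomial time if and only if $\lambda(n)=O(\log n)$. The same holds for Ising models on arbitrary graphs.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} and Corollary~\ref{cor:threshold} are conditional, and they concern classical computation, since quantum computers break SXDH. The hard models use external fields and couplings of both signs. Estimates given only by a sampler, with no way to approximate \eqref{eq:ratio}, are outside the scope of the results.
\end{remark}

\section{Conclusions}
\label{sec:conc}

A linear number of samples determines any Ising model on the square grid to within a small constant in total variation. Under SXDH, however, no polynomial-time procedure can always turn samples into a usable density once the width is superlogarithmic. This holds whatever the training objective and however expressive the energy function. The exponential dependence on the width in existing algorithms is thus unavoidable for density estimation as well as for graph recovery, here for a computational reason. It remains open whether the same threshold follows from a post-quantum assumption, or from the existence of one-way functions alone.

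\newpage
\section*{Appendix}

\subsection*{A. Results used from the literature}

We use three published results.

\begin{enumerate}
\item[(A1)] \citep{klivans2017} Given $\lambda$, $\eta\in(0,1)$ and samples from an Ising model of width at most $\lambda$, one can estimate every coupling to within $\eta$, with probability at least $9/10$, in time $e^{O(\lambda)}\mathrm{poly}(n,1/\eta)$.

\item[(A2)] \citep{mccoll1981} A crossing of two wires can be replaced by a planar NAND circuit of constant size that transmits both values. It computes $f=x\oplus y$, and then $f\oplus x$ and $f\oplus y$.

\item[(A3)] \citep{valiant1981} A planar graph with $N$ vertices and maximum degree at most four can be drawn, in polynomial time, in a grid of side $O(N)$. Vertices become distinct grid points and edges become internally disjoint grid paths that avoid the other vertices.
\end{enumerate}

\subsection*{B. Proofs}

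\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Put $\eta=\epsilon/(8n^2)$ and obtain estimates $\widehat J_{ij}$ from (A1). Comparing configurations that differ only at spin $i$ gives
\[
\E\Big[x_i\exp\Big(\sum_jJ_{ij}x_j\Big)\Big]=e^{-b_i}P(x_i=0).
\]
The variable inside the expectation lies in $[0,e^\lambda]$. Also $P(x_i=0)\ge e^{-\lambda}/2$, so the expectation is at least $e^{-2\lambda}/2$. By Hoeffding's inequality, $e^{O(\lambda)}\mathrm{poly}(n,1/\eta)$ samples estimate all these expectations and probabilities to within a factor $e^\eta$, with probability at least $9/10$.

Using $\widehat J$ in place of $J$ changes each empirical expectation by a factor of at most $e^{n\eta}$. We thus obtain $|\widehat b_i-b_i|\le(n+2)\eta$, and hence $|\widehat H-H|\le4n^2\eta$ everywhere. The fitted model satisfies $\widehat P\ge e^{-8n^2\eta}P$, so $\TV(P,\widehat P)\le\epsilon$.
\end{proof}

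\begin{proof}[Proof of Proposition~\ref{prop:embed}]
Write $\omega_i=\ln|S_i|\in[0,m]$, and $\omega(w)=\omega_i$ for $w\in S_i$. Then
\begin{equation}
\label{eq:mass}
\sum_{w\in S}e^{-\omega(w)}=K.
\end{equation}

\textit{The network.} We build a directed acyclic network from five kinds of node, each meeting at most three wires. A \textit{source} has one unconstrained output, and a \textit{sink} has one unconstrained input. A \textit{copy} node repeats its input on one or two outputs. A \textit{NAND} node has two inputs and one output. A \textit{test} node requires its single input to equal $1$.

For each $j\le m$ there is a \textit{bus}: a path from a source through copy nodes $c_{j,1},\dots,c_{j,m}$ to a sink. For each $h\le m$ there is a copy of $C$ whose $j$th input is the second output of $c_{j,h}$ and whose output enters a test node. Copy nodes provide fan-out, and unused values enter sinks. \textit{Block} $h$ consists of the nodes $c_{1,h},\dots,c_{m,h}$ and this copy of $C$, including its input wires and its test.

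Draw the network in the plane with polynomially many crossings, each involving two wires. Replace every crossing by the gadget (A2), built from NAND and copy nodes.

\textit{The energy.} Place a spin at each end of each wire of the resulting planar network, and introduce the following penalties:
\begin{itemize}
\item $(x-y)^2$ for the two ends of a wire, and for the input and each output of a copy node;
\item $xy+2xz+2yz-2x-2y-3z+3$ for a NAND node with inputs $x,y$ and output $z$;
\item $1-x$ for the input of a test node.
\end{itemize}
Each penalty is zero when its constraint holds and at least $1$ otherwise. Let $\Pen$ be their sum, written as a multilinear polynomial. Its quadratic coefficients have absolute value at most $2$, and its linear coefficients at most $4$. Its interaction graph arises by replacing each node with a subgraph of a triangle, so it is planar with maximum degree at most three.

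For a configuration $x$, let $w^h\in\{0,1\}^m$ list the input spins of $c_{1,h},\dots,c_{m,h}$. Define
\[
\Phi(x)=\frac1m\sum_{h=1}^m\sum_{i=1}^K\omega_i\,w^h_i\ \ge0,\qquad H(x)=\beta\,\Pen(x)+\Phi(x),
\]
and call $e^{-H(x)}$ the \textit{weight} of $x$. Every coefficient of $\Phi$ lies in $[0,1]$. Configurations with zero penalty correspond bijectively to inputs $w\in S$ and have weight $e^{-\omega(w)}$. By \eqref{eq:mass}, their total weight is $K$.

\textit{Counting faults.} Divide the penalties into \textit{parts}: one for each node of the original network, one for each crossing gadget, and one for each wire segment between these. Each part involves a bounded number of spins, and there are at most $n$ parts if $a_0$ is large. A part is \textit{faulty} if its penalty is nonzero. The \textit{record} of a configuration lists its faulty parts and the values of all spins that they involve. There are at most $(c_0n)^k$ records with $k$ faulty parts, where $c_0$ is an absolute constant.

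A configuration is determined by its record together with any one pair $(h,w^h)$. To see this, consider first bus $j$. If no part on it is faulty, all spins along it equal $w^h_j$. Otherwise every spin along it is recorded, or is joined to a recorded spin by equalities that hold. Next take the remaining nodes and wires of the original network in topological order. The outputs of a node are recorded or are determined by its inputs. The value on a wire after each segment or crossing is recorded or equals the value before it. Finally, the interior spins of a crossing gadget are recorded or are determined by its two inputs.

Call a block \textit{intact} if none of its nodes is faulty and no segment or crossing on its wires is faulty. An intact block $h$ has $w^h\in S$. A faulty part affects at most two blocks. Now fix $k\ge1$, consider the configurations with exactly $k$ faulty parts, and put $\theta=c_0ne^{2-\beta}$. All of them satisfy $\Pen\ge k$.

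Suppose that $2k<m$. At least $m-2k$ blocks are intact. Choose an intact block $h$ with the smallest value of $\omega(w^h)$. Then
\[
\Phi(x)\ \ge\ \frac{m-2k}{m}\,\omega(w^h)\ \ge\ \omega(w^h)-2k.
\]
Summing over $h$, over $w^h\in S$ and over records, and using \eqref{eq:mass}, the total weight is at most
\[
m\,K\,(c_0n)^ke^{2k-\beta k}=mK\theta^k.
\]

Suppose instead that $2k\ge m$. There are $2^m\le4^k$ choices of $w^1$, and $\Phi\ge0$. The total weight is at most $(4c_0ne^{-\beta})^k\le mK\theta^k$.

Since $\beta\ge3\ln n$, we have $\theta\le1/2$ if $a_0$ is large. Summing over $k$, the weight of all configurations is at most $K(1+2m\theta)$.

\textit{Moving to the grid.} Draw the interaction graph in the grid by (A3). Consider a quadratic term $Jx_ux_v$ of $\Pen$ whose edge is drawn as a path $u,y_1,\dots,y_\ell,v$. Identify each $y_j$ with its spin and put $y_0=x_u$. Replace the term by
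\begin{equation}
\label{eq:path}
Jy_\ell x_v+3\sum_{j=1}^{\ell}(y_j-y_{j-1})^2.
\end{equation}
Call link $j$ \textit{broken} if $y_j\ne y_{j-1}$. With no broken links, \eqref{eq:path} equals $Jx_ux_v$. With $b\ge1$ broken links, it is at least $Jx_ux_v-2+3b\ge Jx_ux_v+b$.

Give the $f$ unused grid sites no fields or couplings, and let $P$ be the resulting model. At any site, the field has absolute value at most $(4+3\cdot3)\beta+1$, and the absolute values of the couplings sum to at most $3\cdot6\beta$. The width is therefore at most $32\beta$.

Call a grid configuration \textit{valid} if its original spins have zero penalty and no link is broken. Valid configurations have total weight $2^fK$. The path spins are determined by the original spins and the set of broken links, and there are at most $n$ links. So all grid configurations together have weight at most $2^fK(1+2m\theta)(1+e^{-\beta})^n$. Using $1-1/r\le\ln r$, we get
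\[
P(x\text{ is not valid})\le2m\theta+ne^{-\beta}\le n^3e^{-\beta},
\]
again for large $a_0$.

Let $\Enc(w)$ be the valid configuration with input $w$ and independent fair bits at the unused sites. It is computable from $C$ and $n$ alone. Each of its values has weight $e^{-\omega(w)}$, which proves (ii). Moreover, $P$ conditioned on validity is exactly the law of $\Enc(w)$ for balanced $w$, which proves (i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hidden}]
We treat $\G_1$; the other case is symmetric. Let $(g_1^\alpha,g_1^\gamma,g_1^\xi)$ be the DDH challenge. For fresh uniform $s,s'\in\F_p$ we can compute $(g_1^\sigma,g_1^\tau)$, where
\[
\sigma=s\gamma+s',\qquad \tau=s\xi+s'\alpha.
\]
If $\xi=\alpha\gamma$, then $\sigma$ is uniform and $\tau=\alpha\sigma$. Otherwise $(\sigma,\tau)$ is uniform on $\F_p^2$. Given the challenge, repetitions are independent.

Choose a uniformly random basis $f_1,\dots,f_D$ of $\F_p^D$, with dual basis $f_1^*,\dots,f_D^*$. Draw the $\G_2$ vectors from the span $W$ of the last $d'$ dual vectors. Form each $\G_1$ vector as
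\[
\Big[\sigma f_1+\tau f_2+\sum_{h=3}^{d+1}s_hf_h\Big]_1,
\]
with a fresh pair $(\sigma,\tau)$ and fresh uniform $s_h$. This needs only $g_1^\sigma$, $g_1^\tau$ and the known basis.

If $\xi=\alpha\gamma$, these vectors are uniform in $V=\mathrm{span}(f_1+\alpha f_2,f_3,\dots,f_{d+1})$, of dimension $d$. Otherwise they are uniform in $V=\mathrm{span}(f_1,\dots,f_{d+1})$. In both cases $V\perp W$, since $d+1\le D-d'$. The general linear group acts transitively on flags $V\subseteq W^\perp$ of given dimensions, so the pair $(V,W)$ is uniform. We have therefore produced $\mathcal S_q(d,d')$ in the first case and $\mathcal S_q(d+1,d')$ in the second.

A uniform $\xi$ equals $\alpha\gamma$ with probability $1/p\le2^{-\kappa}$. All random choices can be generated from fair bits with total error at most $2^{-\kappa}$ in each of the two experiments. The advantage thus decreases by at most $2^{2-\kappa}$.
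\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We may take $T$ to be an integer. Put
\[
K=\kappa,\qquad D=K+1,\qquad \delta=8/\sqrt K,\qquad \beta=6\ln T,\qquad q=T+D.
\]
We define a game with parameters $r\in\{1,\dots,K\}^K$ and dimension pairs $(d_i,d_i')_{i\le K}$.

\begin{enumerate}
\item Generate the groups, and run the sources $\mathcal S_q(d_i,d_i')$ independently. Denote their subspaces by $V_i,W_i$. The first $D$ vectors in $\G_2$ from source $i$ form its \textit{key}.

\item Build a circuit $C$ that accepts exactly the strings $(u_i,[v]_1)$ such that $v\in\F_p^D$ is orthogonal to every vector in key $i$. It has size $\mathrm{poly}(\kappa)$. We choose $a$ so that $n\ge\kappa^a$ meets the size condition of Proposition~\ref{prop:embed}.

\item Create $T+2$ samples. For each one, pick a uniform label $i\le K$, take the next unused $\G_1$ vector $[v]_1$ of source $i$, and output $\Enc(u_i,[v]_1)$.

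\item Run the learner on the first $T$ samples. Let $x,x'$ be the last two, with labels $i,i'$. Evaluate \eqref{eq:ratio} at $x,x'$, divide by $\ln p$, and round to the nearest integer. The game is \textit{won} if the result equals $r_i-r_{i'}$.
\end{enumerate}
The learner and the evaluation are cut off after $T$ steps, in which case the game is lost. Given the outputs of the sources, the game runs in time $T^{O(1)}$.

\textit{The real game} has $(d_i,d_i')=(r_i,D-r_i)$, so that $W_i=V_i^\perp$. We show that it is won with probability at least $7/K$, for every $r$.

The space $W_i$ has at most $2p^{D-2}$ hyperplanes, and each contains all of key $i$ with probability $p^{-D}$. Hence, except with probability $K/p$, every key spans its $W_i$. Condition on groups, subspaces and keys for which this holds. Then
\[
S_i=\{(u_i,[v]_1):v\in V_i\},\qquad |S_i|=p^{r_i},
\]
and the samples are independent encodings of the balanced distribution. Let $P$ be the grid model from Proposition~\ref{prop:embed}. Its width is at most $192\ln T$. By part (i), we may replace all the samples with samples from $P$ at a cost of $(T+2)n^3T^{-6}$ in probability.

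With probability at least $1/2$ the learner then outputs $Q$ with $\sum_y\min\{P(y),Q(y)\}=1-\TV(P,Q)\ge\delta$. For such a $Q$ define
\[
B=\Big\{y:\ \frac\delta4\le\frac{Q(y)}{P(y)}\le\frac4\delta\Big\}.
\]
Points with a larger ratio have total $P$-mass at most $\delta/4$, and points with a smaller ratio have total $Q$-mass at most $\delta/4$. Therefore $P(B)\ge\delta/2$. The last two samples are independent of $Q$, so the learner succeeds and both lie in $B$ with probability at least $\delta^2/8=8/K$. Except with probability $2n^3T^{-6}$, both are also values of $\Enc$. When all this happens, Proposition~\ref{prop:embed}(ii) gives
\[
\Big|\ln\frac{Q(x')}{Q(x)}-(r_i-r_{i'})\ln p\Big|\le2\ln\frac4\delta=\ln\frac K4.
\]
Since $1+\ln(K/4)<\frac14\ln p$ for large $\kappa$, the rounded value is correct. The probability of winning is thus at least
\[
\frac8K-\frac{(T+4)n^3}{T^6}-\frac Kp\ \ge\ \frac7K,
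\]
where we used $T\ge n\ge K$ and $p\ge2^K$.

\textit{The null game} has $(d_i,d_i')=(1,1)$ for all $i$. Here the labels and the rounded value do not depend on $r$. If $r$ is uniform and $i\ne i'$, then $r_i-r_{i'}$ takes any given value with probability at most $1/K$. Also $i=i'$ with probability $1/K$. So there is a fixed $r$ for which the null game is won with probability at most $2/K$.

Fix this $r$. We can pass from the real game to the null game by lowering one dimension at a time, which takes $K(D-2)<K^2$ steps. At some step the winning probability changes by at least $5/K^3$. The two games at that step differ in one source only. By simulating the other sources, we obtain a circuit of size $T^{O(1)}$ to which Lemma~\ref{lem:hidden} applies. The resulting DDH advantage is at least $5\kappa^{-3}-O(2^{-\kappa})\ge\kappa^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
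Take $a$ from Theorem~\ref{thm:reduction}, and put $\kappa=\lfloor n^{1/a}\rfloor$. If $c\le1/(3a)$, then $n^{-c}\ge8/\sqrt\kappa$ for large $n$, so error $1-n^{-c}$ is small enough for that theorem.

For (i), take $T=n^A$. A learner that succeeds for infinitely many $n$ gives, for infinitely many $\kappa$, circuits of size $\kappa^{O(A)}$ with advantage at least $\kappa^{-3}$. One of the two groups occurs infinitely often, contradicting SXDH.

For (ii), require also that $c\le\eta/(2a)$, and take $T=e^{\lambda/200}\ge n$. A learner with time $T$ gives a circuit of size $e^{O(n^c)}\le2^{\kappa^\eta}$ with advantage $\kappa^{-3}>2^{-\kappa^\eta}$. For large $n$ this contradicts subexponential SXDH.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
If $\lambda(n)=O(\log n)$, apply Proposition~\ref{prop:upper}. Otherwise, for every $A$ there are infinitely many $n$ with $\lambda(n)\ge200A\ln n$. For grid models, Theorem~\ref{thm:main}(i) then excludes time $n^A$ for every $A$. For arbitrary graphs and general $n$, use the largest square grid with at most $n$ sites and add independent fair spins. These act as unused sites in Proposition~\ref{prop:embed}, so the same proofs apply.
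\end{proof}

\end{document}
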